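\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\sE}{\mathsf E}
\newcommand{\sr}{\mathsf r}
\newcommand{\se}{\mathsf e}
\newcommand{\bM}{\mathbf M}
\newcommand{\ba}{\mathbf a}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\hs}[1]{\|#1\|_{\rm HS}}
\newcommand{\smin}{s_{\min}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
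\title[The local circular law for sparse matrices]{The local circular law for sparse non-Hermitian matrices: edge, bulk and origin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A_n=(\xi_{ij}\delta_{ij})_{i,j=1}^n$, where the $\xi_{ij}$ are i.i.d., centered, with unit variance and finite moments, and the $\delta_{ij}$ are i.i.d.\ Bernoulli$(p_n)$. Assuming only $np_n\to\infty$, we find the scales on which the eigenvalues of $A_n/\sqrt{np_n}$ follow the circular law around each point of the closed unit disk. At every nonzero point, the spectral edge included, the law holds on the scale $r_n$ if and only if $nr_n^2\to\infty$. At the origin the critical scale is the larger of $n^{-1/2}$ and $e^{-(1/2+o(1))np_n}$, when $\xi_{ij}$ has no atom at zero.
\end{abstract}
\maketitle

\section{Introduction}

The empirical spectral distribution (ESD) of a matrix is the uniform measure on its eigenvalues. For an $n\times n$ matrix with i.i.d.\ centered entries of variance $1/n$, the ESD tends to the uniform law on the unit disk. This is the circular law. Tao and Vu \cite{TV} proved it in full generality, completing a long line of work built on Girko's Hermitization; see \cite{BC} for the history.

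We study its sparse version. Let $A_n$ have entries $\xi_{ij}\delta_{ij}$, where the $\xi_{ij}$ are copies of a complex random variable $\xi$, the $\delta_{ij}$ are Bernoulli$(p_n)$, and all of them are independent. After earlier results for $np_n\ge n^{\eps}$ (see \cite{Wood}), Basak and Rudelson \cite{BR} proved the circular law for real sub-Gaussian $\xi$ and $np_n=\omega(\log^2n)$. The optimal range of $p_n$ was reached by Rudelson and Tikhomirov, and for complex $\xi$ by Sah, Sahasrabudhe and Sawhney.

\begin{thm}[\cite{RT,SSS}]
If $\xi$ is centered with unit variance, $p_n\to0$ and $np_n\to\infty$, then the ESD of $A_n/\sqrt{np_n}$ converges weakly to the circular law, in probability.
\end{thm}

These theorems count eigenvalues in sets of fixed size. Basak and Rudelson also raised the question of smaller scales.

\begin{dfn}
Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $A_n/\sqrt{np_n}$ and let $r_n\to0$. The \emph{local circular law} holds at $z$ on the scale $r_n$ if, for every $f\in C_c(\C)$,
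\[
\frac1{nr_n^2}\sum_{i=1}^nf\Big(\frac{\lambda_i-z}{r_n}\Big)-\frac1\pi\int_{|z+r_n\zeta|<1}f(\zeta)\,d\zeta\longrightarrow0\quad\text{in probability.}
\]
\end{dfn}

For dense matrices this was proved for $r_n\ge n^{-1/2+\eps}$ in \cite{BYY,Yin}, and in the bulk with a logarithmic factor in place of $n^\eps$ in \cite{GNT}. For sparse matrices with $np_n\ge n^\eps$, He \cite{He} treated the edge of the Erd\H os--R\'enyi digraph and Osman \cite{Os} the bulk of complex matrices; both also obtained universality. Alt and Timhadjelt \cite{AT} reached degrees slightly below $\log n$ with a local law for the Hermitization, and deduced delocalization of eigenvectors. Their error terms are too large to count eigenvalues on polynomially small scales. Our main result covers every diverging degree and every point of the closed disk.

\begin{thm}\label{main}
Let $\xi$ be centered, with unit variance and finite moments of all orders. Let $np_n\to\infty$ and $r_n\to0$.
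\begin{enumerate}
\item[(i)] If $0<|z|\le1$, the local circular law holds at $z$ on the scale $r_n$ if and only if $nr_n^2\to\infty$.
\item[(ii)] Put $d_n=np_n\P(\xi\ne0)$. The local circular law holds at $z=0$ if $nr_n^2\to\infty$ and $r_n\ge e^{-(1/2-\eps)d_n}$ for some fixed $\eps>0$. It fails if $r_n=O(\max\{n^{-1/2},e^{-d_n/2}\})$.
\end{enumerate}
\end{thm}

\begin{rmk}[Macroscopic scale]
The proof of (ii) uses only that $r_n\operatorname{supp}f$ stays in a compact subset of the open disk. Taking $r_n=1$ recovers the convergence in probability of \cite{BR}.
\end{rmk}

\begin{rmk}[What is not proved]
We do not treat entries with only finitely many moments, almost sure convergence, or the scales between $e^{-d_n/2}$ and $e^{-(1/2-o(1))d_n}$ at the origin.
\end{rmk}

\subsection*{Outline of the paper}
Section \ref{s:prelim} reduces Theorem \ref{main} to three results, on the smallest singular value, the interior of the disk, and the edge. Sections \ref{s:diag} and \ref{s:tail} control the diagonal of the resolvent. Sections \ref{s:path}--\ref{s:dens} study its dependence on the shift $z$ and settle the interior. Section \ref{s:smin} bounds the smallest singular value, Section \ref{s:edge} treats the edge, and Section \ref{s:end} concludes.

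\section{Preliminaries and Proof Outline}\label{s:prelim}

Write $p=p_n$, $d=np$ and $X=A_n/\sqrt d$. Moving an atom of $\xi$ at zero into $p$ does not change $X$, so we assume $\xi\ne0$ almost surely. An entry of $X$ satisfies $n\E|X_{11}|^q=O(d^{1-q/2})$ for $q\ge2$. We put $\av{f}=n^{-1}\sum_jf_j$ and $\E_\Omega=\E[\one_\Omega\,\cdot\,]$. Constants may depend on the law of $\xi$ and on fixed parameters, and $n$ is large.

\subsection{Hermitization}
Let $Y=X-z$ and $w=|z|^2$. For $\eta>0$ set
\[
\mathbf K=\begin{pmatrix}\eta&Y\\-Y^*&\eta\end{pmatrix},\qquad R=\mathbf K^{-1}=\begin{pmatrix}P&-W\\W^*&Q\end{pmatrix},\qquad F(z,\eta)=\log\det(YY^*+\eta^2).
\]
Thus $P=\eta(YY^*+\eta^2)^{-1}$ and $Q=\eta(Y^*Y+\eta^2)^{-1}$. Put $a_i=P_{ii}$, $b_i=Q_{ii}$, $m=\av a=\av b$, $\av W=n^{-1}\Tr W$ and $\rho=n^{-1}\Tr PQ\ge0$. Direct computation gives
\begin{gather}
\partial_\eta F=2nm,\qquad\partial_{\bar z}F=-n\av W,\qquad\Delta F=4n\rho,\label{F}\\
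\|R\|\le\eta^{-1},\qquad RR^*=R^*R=\eta^{-1}(P\oplus Q),\qquad\hs{\partial_zR}^2=\hs{\partial_{\bar z}R}^2=n\rho/\eta^2,\label{ward}\\
0\le F(z,\eta)-F(z,0)\le Cn\eta m\log(2+\eta/\smin(Y)).\label{log}
\end{gather}
Moreover $\eta P,\eta Q$ increase and $P/\eta,Q/\eta$ decrease in $\eta$; we refer to this as \emph{monotonicity}. Since $\Delta F(\cdot,0)=4\pi\sum_i\delta_{\lambda_i}$, the next lemma lets us work with some $\eta>0$.

\begin{lem}[Replacement lemma]\label{repl}
Let $u_n\le v_n$ be random subharmonic functions on a disk. Suppose that $\Delta v_n\to\nu$ vaguely, and $v_n-u_n\to0$ locally in measure, both in probability. Then $\Delta u_n\to\nu$ vaguely, in probability.
\end{lem}
\begin{proof}
Pass to a subsequence along which both hypotheses hold almost surely. On a smaller disk, Riesz's decomposition gives harmonic $H_n$ such that $v_n-H_n$ converges in $L^1$ to some $v$ with $\Delta v=\nu$. The functions $u_n-H_n$ are subharmonic, locally bounded above uniformly, and converge to $v$ in measure. Such a sequence is precompact in $L^1_{\rm loc}$ \cite[Theorem 4.1.9]{Ho}, so it converges to $v$ there.
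\end{proof}

\subsection{Deleting a vertex}
A prime refers to the minor $X'$ without the first row and column. Primed vectors and matrices are extended by zero. Let $x=(X_{j1})_{j\ge2}$ and $y=(\bar X_{1j})_{j\ge2}$. We write $\E'$ for expectation given $X'$, and $\E_x,\E_y$ for expectation over the first column, respectively row. Set
\[
S=\eta+x^*P'x,\quad T=\eta+y^*Q'y,\quad \se=X_{11}-y^*W'^*x,\quad u=\se-z,\quad D=ST+|u|^2.
\]
View $\mathbf K$ and $R$ as arrays of $2\times2$ blocks. Schur's formula, used in this form in \cite{RP,AT}, gives
\begin{equation}\label{schur}
R_{11}^{-1}=\bM:=\begin{pmatrix}T&u\\-\bar u&S\end{pmatrix},\quad (a_1,b_1,W_{11})=\frac{(S,T,u)}D,\quad F-F'=\log D,\quad R-R'=U\bM^{-1}\tilde U.
\end{equation}
Here $U=R_{\cdot1}\bM$ and $\tilde U=\bM R_{1\cdot}$ have first block $I$, and their other blocks are those of $-R'\mathbf K_{\cdot1}$ and $-\mathbf K_{1\cdot}R'$. So $\hs U^2=\hs{\tilde U}^2=(S+T)/\eta$. As $R-R'$ has rank at most two,
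\begin{equation}\label{rank}
\av{|a-a'|+|b-b'|}\le4/(n\eta).
\end{equation}
The same bound holds when a single row is changed. Passing to $X^*$ exchanges $(a,S,x)$ with $(b,T,y)$, and we use mirror images of our estimates without comment.

Let $E=\big(\sum_{j\ne l}\bar x_jP'_{jl}x_l,\ \sum_{j\ne l}\bar y_jQ'_{jl}y_l,\ \se\big)$. Computing second moments and using \eqref{ward},
\begin{gather}
\E_x|\se|^2\le\frac T{n\eta},\qquad\E'|E|^2\le C\frac{\eta+m'}{n\eta},\qquad n\E'\big[|x_j|^2|E|^2\big]\le C\frac{\eta+m'+a_j'}{n\eta},\label{var}\\
\E'|E(z)-E(z')|^2\le Cn^{-2}\hs{R'(z)-R'(z')}^2.\label{dvar}
\end{gather}
Rosenthal's inequality in Hilbert space \cite{Pi}, applied to $\sum_jx_jP'^{1/2}e_j$, gives for $q\ge2$
\begin{equation}\label{ros}
\E'S^q\le C_q(\eta+m')^q+C_qd^{1-q}\av{a'^q}.
\end{equation}

The following concentration lemma is in the spirit of Chatterjee's exchangeable pairs \cite{Ch}.

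\begin{lem}\label{drift}
Let $g_j\ge0$ be functions of $X$ that are permuted when the vertices are relabelled. Let $Z=\av g$, and let $Z^*$ be invariant under relabelling. Let $Z',Z^{*\prime}$ be functions of $X'$ within $\eps$ of $Z,Z^*$, and let $\theta_1,\theta_2,\lambda\in(0,1)$. Suppose that $Z\le1$ on $\{Z^*\le2\theta_2\}$, and that $\E'g_1\le(1-\lambda)Z'$ on $\{Z'\ge\theta_1/2,\ Z^{*\prime}\le2\theta_2\}$. Then
\[
\P(Z\ge\theta_1,\ Z^*\le\theta_2)\le C\theta_1^{-1}\exp(-c\lambda\min(\theta_1,\theta_2)/\eps).
\]
\end{lem}
\begin{proof}
We may assume $\eps\le\lambda\theta_1/4$. Let $\mathcal E_j=\{Z\ge\theta_1-j\eps,\ Z^*\le\theta_2+j\eps\}$, and define $\mathcal E'_j$ likewise. Then $\mathcal E_j\subset\mathcal E'_{j+1}\subset\mathcal E_{j+2}$. As long as $(j+2)\eps\le\min(\theta_1,\theta_2)/2$, exchangeability gives
\[
\E_{\mathcal E_j}Z=\E_{\mathcal E_j}g_1\le(1-\lambda)\E_{\mathcal E'_{j+1}}Z'\le(1-\lambda/2)\E_{\mathcal E_{j+2}}Z.
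\]
Iterate this inequality.
\end{proof}

\subsection{Exceptional cycles}
Regard $X$ as a weighted digraph, with loops counted as cycles. Fix $\eps_0=1/40000$ and a large constant $C_0$. The \emph{weight} of a directed path or cycle is the product of $C_0|X_{ij}|$ over its edges. A cycle is \emph{short} if its length is at most $C_0\log n/d$. Let $\Omega$ be the event that all cycles have weight at most $d^{-1/10}$, all paths have weight at most $n^{\eps_0}$, and distinct short cycles are disjoint. Then
\begin{equation}\label{omega}
\Omega\subset\Omega',\qquad\P(\Omega'\setminus\Omega)=o(1/n),\qquad\P(\Omega^c)=o(1).
\end{equation}
It suffices to check that vertex $1$ lies in a forbidden configuration with probability $o(1/n)$. Apply Markov's inequality to the $q$-th power of the weight, with $q=4$ for cycles and $q=2/\eps_0$ for paths. After summing over vertices, each edge contributes $nC_0^q\E|X_{11}|^q=O(1/d)$, and closing a cycle costs a further $1/n$. Two intersecting short cycles give a connected graph with $l\le2C_0\log n/d$ vertices and $l+1$ edges. The expected number of these through vertex $1$ is at most $n^{-2}\sum_l(Cd)^{2l}=n^{-2+o(1)}$.

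\subsection{The three ingredients}
Fix $\tau,\gamma\in(0,1/25]$ and put $\sr_0^2=\max\{n^{-1},e^{-(1-2\gamma)d}\}$.

\begin{thm}[Smallest singular value]\label{t:smin}
{\rm(i)} If $|z_n|\le1-\tau$ and $|z_n|/\sr_0\to\infty$, then
\[
\lim_{\eps\to0}\limsup_n\P(\smin(X-z_n)\le\eps/n)=0.
\]
{\rm(ii)} If $1/2\le|z_n|\le2$, then $\P(\smin(X-z_n)\le e^{-\log^6n})\to0$.
\end{thm}

We distinguish the \emph{bulk case} (B), where $\sr=n^{-1/2}$ and $2\tau\le|z|\le1-2\tau$, and the \emph{origin case} (O), where $\sr=\sr_0$ and $|z|\le1-2\tau$. Let $\varphi$ be a smooth radial probability density supported in the disk of radius $\sr$, rescaled from a fixed one that is positive on the open unit disk. Put $\bar\rho=\varphi*\varphi*\rho$.

\begin{thm}[Interior]\label{t:dens}
In both cases, if $\eta\le\sr$ and $\eta/\sr^2\to\infty$, then $\E_\Omega|\bar\rho(z,\eta)-1|\to0$ uniformly in $z$.
\end{thm}

\begin{thm}[Edge]\label{t:edge}
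Let $|z_0|=1$, $r_n\to0$, $nr_n^2\to\infty$, and write $z=z_0+r_n\zeta$. There are $\eta_n>0$ such that, in probability and as functions of $\zeta$, we have $\rho(z,\eta_n)\to\one(\Re\bar z_0\zeta<0)$ vaguely, and $(F(z,\eta_n)-F(z,0))/(nr_n^2)\to0$ locally in measure.
\end{thm}

The difficulty in Theorem \ref{t:dens} is that $m$ differs from its dense counterpart by an amount of order $1/d$, far above the precision needed. We never identify this correction. Since $\partial_\eta\rho=\frac12\Delta m$, it is enough to bound second differences of $m$ in $z$. We bound them by $h^{-1-c}$, where $h=\eta/\sr^2$, and this is summable over dyadic $h$. The gain $h^{-c}$ comes from fluctuation averaging, an idea going back to \cite{EYY}. At the edge we need a further cancellation, analogous to the cusp fluctuation averaging of \cite{AEK}.

\section{The diagonal of the resolvent}\label{s:diag}

Let $m_*$ be the positive fixed point of $\mathcal A(m)=(\eta+m)/(w+(\eta+m)^2)$. Put $s_*=\eta+m_*$ and $D_*=w+s_*^2=s_*/m_*\ge1$. For $|z|\le1-\tau$ we have $m_*\le1$, $s_*^2\ge\tau$, and
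\[
-1\le\lambda_*:=\mathcal A'(m_*)=(w-s_*^2)/D_*^2\le1-c.
\]
In particular $m_*$ is smooth in $(z,\eta)$ with bounded derivatives, and $m_*\ge c$ for $\eta\le1$.

Fix a large integer $k$. For a large parameter $h\ge h_0$ put
\[
H=h^{3/4},\quad\Lambda=H^{1/(k-1)},\quad L=\Lambda^2,\quad\phi(t)=\min(t^k,Ht),\quad K=2/\sqrt\tau.
\]
Call $(z,\eta)$ \emph{admissible} if $|z|\le1-\tau$, $h/n\le\eta\le1$, and either $|z|\ge\tau$ (case B) or $\eta+w\ge h\sr_0^2$ (case O). With $\bar m=(3m_*-m)/2$, define
\[
g_j=|a_j-\bar m|+|b_j-\bar m|+(\phi(a_j)-\phi(K))_++(\phi(b_j)-\phi(K))_+,
\]
and set $Z=\av g$ and $Z^*(\eta)=\sup_{\eta'\ge\eta}Z(\eta')$. Then $Z\ge3|m-m_*|$ and $\av{|a-m_*|+|b-m_*|}\le2Z$. By \eqref{rank}, deleting a vertex changes $Z$ and $Z^*$ by at most $CH/(n\eta)\le Ch^{-1/4}$.

\begin{lem}\label{l:cond}
There is $\theta_0>0$ such that the following hold whenever $(z,\eta)$ is admissible and $Z^{*\prime}\le\theta_0$.
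\begin{enumerate}
\item[(i)] $\P'\big(\eta+\sum_j|y_j|^2\min(b_j',1)<\frac3{2K}\big)\le e^{-cd}$, with $c$ independent of $k$. Also $\P'(T<1/K)\le e^{-cd}+C/h$.
\item[(ii)] In case B, $\E_x\phi(a_1)\le C$.
\item[(iii)] In case O, let $\varpi=\max\{n^{-2},e^{-(1-\gamma)d}\}$. Then $\varpi\le Ch^{-1-\gamma}$, and
\[
\P'(T\le t)\le Ce^{-c/\sqrt t}+C\varpi\quad(t\le1),\qquad\E'[a_1\one(T<1/\Lambda)]\le Ch^{-1-\gamma}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
(i) The quantity has mean at least $0.9\sqrt\tau$. Its summands are independent and nonnegative, with second moments adding up to $O(1/d)$. This gives the first bound, and \eqref{var} gives the second.

(ii) We have $\av{\phi(a')}\le C$. Split $x$ according to whether $a'_j\le\Lambda$. Use \eqref{ros} with $q=k$ for the first part and the first moment for the second. This gives $\E'\phi(S)\le C$. If $|\se|\le\tau/2$ then $a_1\le CS$. The opposite event has $\P_x$-probability at most $CT/h$, and always $a_1\le1/T$. So it contributes at most $CH/h$.

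(iii) We use Ess\'een's Fourier method. Let $\mathsf g$ be a circular complex Gaussian vector with covariance $Q'$, and let $\tilde y$ be the difference of two independent copies of $y_2$. Then
\[
\E'e^{-\lambda T}\le\E'\E_{\mathsf g}e^{2i\sqrt\lambda\Re\mathsf g^*y}\le\E_{\mathsf g}e^{-\Psi},\qquad\Psi=\sum_j\E_{\tilde y}\sin^2(\sqrt\lambda\Re\bar{\mathsf g}_j\tilde y).
\]
The mean $\E_{\mathsf g}\Psi=\frac12\sum_j\E(1-e^{-\lambda|\tilde y|^2b'_j})$ is concave and increasing in $\lambda$. All but $C\theta_0n$ of the $b_j'$ exceed a constant. So at $\lambda=Cd$, with $C$ large, this mean is at least $(1-\gamma/2)d$ if $p\le\gamma/10$, and at least $cn$ otherwise. Hence
\[
\E_{\mathsf g}\Psi\ge c\lambda\quad\text{for }\lambda\le\lambda_0:=c^{-1}(1+\gamma/2)\log(1/\varpi).
\]
As a function of a standard Gaussian vector, $\sqrt\Psi$ is $C\sqrt{\lambda/(n\eta)}$-Lipschitz. Thus $\Psi\ge c\lambda/(1+\gamma/2)$ outside probability $Ce^{-c'n\eta}$. Taking $\lambda=\min(1/t,\lambda_0)$ gives
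\[
\P'(T\le t)\le C(e^{-c/t}+\varpi+e^{-cn\eta}).
\]
We may assume $t\ge\eta$. By monotonicity, $T(\eta)\le t$ implies $T(\eta/\sqrt t)\le\sqrt t$. The last display at $\eta/\sqrt t$ therefore proves the tail bound.

Next, $\E_xa_1\le C/(T+w)$. This is clear if $T\ge w$, and otherwise follows as in (ii) with $|z|$ in place of $\tau$. Since $\varpi\le\sr_0^{2+2\gamma}$ and $h\le2\sr_0^{-2}$, we have $\varpi/(\eta+w)\le Ch^{-1-\gamma}$. A dyadic decomposition of $T+w$ finishes the proof.
\end{proof}

\begin{prop}\label{p:weak}
For every $\theta\le\theta_0/4$ there is $h_0$ such that, at admissible points with $h\ge h_0$,
\[
\P(Z^*>\theta)\le Ce^{-cn\eta/H},\qquad\E m^2\le C.
\]
\end{prop}
\begin{proof}
Consider any $\eta$ above the given one, and suppose $Z^{*\prime}\le\theta_0$. Here $o(1)$ refers to $d,h\to\infty$. Since $\av{\phi(a')}\le C$, the $a'_j$ are uniformly integrable, and so are the $b_j'$. By \eqref{var} and the weak law of large numbers, $(S,T,u)-(\eta+m',\eta+m',-z)\to0$ in conditional probability.

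We claim that $\E'[\phi(a_1)\one(a_1>K)]=o(1)$. The event $a_1>K$ forces $T<1/K$, so it is empty for $\eta>1$. In case B the claim follows from Lemma \ref{l:cond}(i),(ii). In case O it follows from (i) and (iii), because $\phi(a_1)\le\min(T^{-k},Ha_1)$ and $\Lambda^k\varpi=o(1)$.

Consequently $\E'g_1=2|\mathcal A(m')-\bar m'|+o(1)$. As $-1\le\lambda_*\le1-c$, for small $\theta_0$ this is at most
\[
(3-c)|m'-m_*|+o(1)\le(1-c/3)Z'+o(1).
\]
Lemma \ref{drift} now gives $\P(Z\ge\theta/2,\ Z^*\le\theta)\le Ce^{-cn\eta/H}$.

By monotonicity, multiplying $\eta$ by $1+\eps$ changes $Z$ by at most $C\eps(1+Z)$. Also $Z\to0$ as $\eta\to\infty$. So if $Z^*(\eta)>\theta$, the event just estimated occurs at one of the points $(1+c\theta)^j\eta$. Summing over $j$ proves the first bound. The second follows from it and from $m(\eta)\le t\,m(t\eta)$ for $t\ge1$.
\end{proof}

\section{Large diagonal entries}\label{s:tail}

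Rare short cycles can produce large $a_j$ whose total contribution to $m$ is of order $1/h$. We show that this does not happen on $\Omega$.

\begin{prop}\label{p:tail}
At admissible points, $\E_\Omega\av{a\one(a>L)}\le Ch^{-1-\gamma}$.
\end{prop}
\begin{proof}
By Proposition \ref{p:weak} and exchangeability, it suffices to bound $a_1\one(a_1>L)$ on $\Omega\cap\{Z^*\le\theta\}$. In case O this is Lemma \ref{l:cond}(iii). Consider case B, and put $\ell=\lceil C_0\log h/d\rceil$.

Since $\|P^{1/2}Ye_i\|^2\le\eta$, every $i$ with $a_i>\Lambda$ satisfies $\sum_j|X_{ji}|\sqrt{a_j}\ge\tau\sqrt{a_i}/2$. On $\Omega$, at most one edge $(j,i)$ lies on a short cycle. If its term is at least $\tau\sqrt{a_i}/4$, call this $j$ the parent of $i$. Otherwise take as parent the index of the largest remaining term. In both cases
\[
a_i\le(4\deg(i)|X_{ji}|/\tau)^2a_j,
\]
where $\deg(i)$ counts the nonzero entries of column $i$.

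Starting from $i_1=1$, follow parents until $a_{i_s}\le\Lambda$ or $s=\ell$. No vertex is repeated. Indeed, a repetition would close a short cycle all of whose edges were chosen by the first rule, and this cycle would have weight at least one. Let $\mathcal X$ be the product of the factors above along the path, so $a_1\le\mathcal Xa_{i_s}$. These factors depend on the distinct columns $i_1,\dots,i_{s-1}$. Summing over all sequences of distinct vertices, we get for fixed $q\ge1$ and large $d$
\begin{equation}\label{paths}
\sum_{s\le\ell}\ \sum_{i_2,\dots,i_s}\E\mathcal X^q\le\ell\,(Cd^{2q})^{\ell-1}\le\ell h^{1/10}.
\end{equation}
If $a_{i_s}\le\Lambda$ and $a_1>\Lambda^2$, then $a_1\le\mathcal X^{3k}\Lambda^{2-3k}$. By \eqref{paths}, this case contributes $O(h^{-2})$.

Otherwise $a_i>\Lambda$ for all $i$ in $I=\{i_1,\dots,i_\ell\}$. Fix this sequence and delete all vertices of $I$, marking the minor by $(I)$. Let $y_i^*$ be row $i$ restricted to $I^c$, and let $\mathbf T=\eta+(y_i^*Q^{(I)}y_j)_{i,j\in I}$. Schur's formula gives $P_{II}\le\mathbf T^{-1}$. So the event
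\[
\mathcal E_I=\{(\mathbf T^{-1})_{ii}>\Lambda\text{ for all }i\in I\}\cap\{Z^{*(I)}\le2\theta\}
\]
occurs. It depends only on the columns outside $I$.

Now $1/(\mathbf T^{-1})_{ii}\ge\mathbf T_{ii}-\|\Pi_i(Q^{(I)})^{1/2}y_i\|^2$, where $\Pi_i$ projects on the span of the vectors $(Q^{(I)})^{1/2}y_j$, $j\ne i$. The subtracted term has mean at most $\ell/h$. Given the minor, the $\mathbf T_{ii}$ are independent. Lemma \ref{l:cond}(i), applied to this minor, yields
\[
\P(\mathcal E_I)\le(e^{-cd}+C/h)^\ell+C\ell^2/h\le C\ell^2/h.
\]
Finally integrate over column $i_\ell$, on which neither $\mathcal X$ nor $\mathcal E_I$ depends. On $\mathcal E_I$, the minor without $i_\ell$ has $Z^*\le3\theta$. So by Lemma \ref{l:cond}(ii), the integral of $a_{i_\ell}\one(a_{i_\ell}>\Lambda)$ is at most $C/H$. Since $\mathcal X$ and $\mathcal E_I$ are independent, \eqref{paths} bounds the total by $C\ell^3h^{1/10-7/4}\le h^{-3/2}$.
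\end{proof}

The same proofs give Propositions \ref{p:weak} and \ref{p:tail} for $X'$ and $\Omega'$.

\section{Dependence on the shift: individual entries}\label{s:path}

Fix case B or O. Let $h\ge h_0$ and $\eta=h\sr^2\le\sr^{2\gamma}$. Then $n^{-1}\le\sr^2\le h^{-1-\gamma}$ and $\eta\le h^{-\gamma}$. Let $\mathcal P$ be a set of at most four admissible points, of diameter $o(1)$, containing a base point $(z_0,\eta)$. Unmarked quantities are evaluated at the base point.

Parameters are chosen in the order $k$, $\theta$, $h_0$, $n$, and $o(1)$ denotes a quantity made arbitrarily small by the last three choices. We write $\alpha\prec\beta$ for $|\alpha|\le L^C\beta$. The exponents in $L^C$ and $h^{-c}$ never depend on $k$. Since $L=h^{3/(2k-2)}$, for large $k$ every loss $L^C$ is absorbed by every gain $h^{-c}$.

Let $\cG=\Omega\cap\{Z^*\le\theta\text{ on }\mathcal P\}$ and $\cG'=\Omega'\cap\{Z^{*\prime}\le2\theta\text{ on }\mathcal P\}$. Then $\cG\subset\cG'$ and $\P(\cG'\setminus\cG)\le Ch^{-1-\gamma}$. For a number $\Theta\ge1$ put
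\[
\sE=\Theta^{-2}\E_{\cG'},\qquad\|\alpha\|_q=(\sE|\alpha|^q)^{1/q},\qquad\|\omega'\|_q=(\sE\av{|\omega'|^q})^{1/q},
\]
the last notation being for sequences indexed by vertices. A variable or event is \emph{negligible} if its $\sE$-mean is $\prec h^{-1-\gamma}$. For variables that are $\prec1$, exchangeability holds under $\sE$ up to negligible errors. The event $\|x\|^2+\|y\|^2>L$ has probability smaller than any power of $h$. We discard it below by H\"older's inequality.

Let $\hat a_j=\min(a_j,L)$, $\hat b_j=\min(b_j,L)$ and $\ba_j=(\hat a_j,\hat b_j)$. Decompose
\[
V=(S,T,u)=\hat V+E+\check V,\qquad\hat V=(\hat S,\hat T,-z)=\Big(\eta+\sum_j|x_j|^2\hat a'_j,\ \eta+\sum_j|y_j|^2\hat b'_j,\ -z\Big).
\]
By Proposition \ref{p:tail}, $|\check V|$ and $\av{a'-\hat a'}$ are negligible.

Choose a smooth nondecreasing $\chi\ge L^{-3}/2$ with $\chi(t)\ge t$, with $\chi(t)=t$ for $t\ge L^{-3}$, and with $\chi'\le1$, $|\chi''|\le C/\chi$. Put
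\[
\tilde D=\chi(ST+|u|^2),\qquad\Phi(S,T,u)=(A,B)=(S,T)/\tilde D.
\]
The first two derivatives of $\Phi$ are $\prec1$ when $|V|\prec1$. Also $(a_1,b_1)=\Phi(V)$ unless $D<L^{-3}$. The latter event is negligible in case O, by Lemma \ref{l:cond}(iii). In case B it forces $|\se|>\tau/2$. So \eqref{var} gives
\begin{equation}\label{crude}
\|\ba_1-\Phi(\hat V)\|_2\prec h^{-1/2}.
\end{equation}

On segments between the vectors $\hat V$ at points of $\mathcal P$, we have $1/\tilde D\le C$ in case B. In case O this holds outside an event of conditional probability $Ce^{-cd}$, even given one entry of $x$ or $y$, by Lemma \ref{l:cond}(i). In that case $h\le2e^d$, so $L^Ce^{-cd}=o(1)$. Moreover $\hat a^l\le1+\phi(a)$ for $l\le k/2$. Thus on $\cG'$, with $V_*=(s_*,s_*,-z_0)$,
\begin{equation}\label{mom}
\E'(\hat S+\hat T+1/\tilde D)^{100}\le C,\qquad\E'|\hat V-V_*|=o(1).
\end{equation}

\begin{lem}\label{l:lin}
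Let $q\in(1,2]$. Let $\omega_j=(\omega^a_j,\omega^b_j)$ be a first or second difference of $\ba_j$ between points of $\mathcal P$, minus a bounded deterministic multiple of $(1,1)$. Define $\omega'$ in the same way from $X'$, and put
\[
\sigma=\Big(\sum_j|x_j|^2\omega'^a_j,\ \sum_j|y_j|^2\omega'^b_j\Big).
\]
Let $J$ be the average of $\partial\Phi/\partial(S,T)$ over one of the above segments. Then
\[
\|\omega_1\|_q+\|\omega'\|_q\le C\|\omega_1-J\sigma\|_q+L^C\big(\sE\av{|\omega-\omega'|}+h^{-1-\gamma}\big)^{1/q}.
\]
\end{lem}
\begin{proof}
Call the last term $\mathcal R$. By exchangeability, $\|\omega'\|_q\le\|\omega_1\|_q+\mathcal R$. The von Bahr--Esseen inequality gives $\E'|\sigma-\av{\omega'}|^q\le Cd^{1-q}\av{|\omega'|^q}$.

Where $1/\tilde D\le C$, the first column of $J$ is bounded by $C\max_{\mathcal P}(1+\hat T)^2$, which does not depend on $x$. The symmetric statement holds for the second column. The exceptional event of case O contributes at most $L^Ce^{-cd}\av{|\omega'|^q}$, as one sees from $|\sigma^a|^q\le\|x\|^{2q-2}\sum_j|x_j|^2|\omega'^a_j|^q$.

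Let $J_*$ be the Jacobian at $V_*$. By \eqref{mom}, we obtain $\|J\sigma-J_*\av{\omega'}\|_q=o(1)\|\omega'\|_q$. Since $\av{a'}=\av{b'}$, the two components of $\av{\omega'}$ agree up to a negligible error. Also $J_*(1,1)^{\mathsf T}=\lambda_*(1,1)^{\mathsf T}$. Hence
\[
\|\omega_1-\lambda_*\av\omega\|_q\le\|\omega_1-J\sigma\|_q+o(1)\|\omega'\|_q+\mathcal R.
\]
Averaging over the vertices bounds $(1-\lambda_*)\|\av\omega\|_q$ by the same expression. As $1-\lambda_*\ge c$, the lemma follows.
\end{proof}

Let $\delta$ denote the difference between two points of $\mathcal P$ at distance $\kappa$, and take $\omega=\delta\ba-(\delta m_*)(1,1)$. We have $\delta\hat S=\sigma^a+\delta\eta+\|x\|^2\delta m_*$ and $\Phi(s_*,s_*,-z)=m_*(1,1)$. So the mean value formula and \eqref{mom} give
\[
\|\delta\Phi(\hat V)-(\delta m_*)(1,1)-J\sigma\|_2=o(\kappa).
\]
By Lemma \ref{l:lin}, \eqref{rank} and \eqref{crude},
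\begin{equation}\label{first}
\|\delta\ba'-(\delta m_*)(1,1)\|_2\le o(\kappa)+L^Ch^{-1/2}.
\end{equation}

From now until the end of Section \ref{s:avg}, fix $|v|\le\sr$ and let
\[
\mathcal P=\{(z_0,\eta),\ (z_0\pm v,\eta),\ (z_0,\eta')\},\qquad\eta'=h^{-\gamma/2}.
\]
Write $\delta f$ for either of $f(z_0\pm v)-f(z_0)$ at level $\eta$, and $\delta^2f$ for their sum. Take
\[
\Theta^2=1+\frac{\eta^2}{n\sr^2}\max_\pm\E_\Omega\hs{\delta R}^2.
\]

\begin{lem}\label{l:second}
Let $\omega=\delta^2\ba$ and $q=1+\gamma/2$, and let $J$ be the Jacobian at $\hat V$. Then $\av{|\omega-\omega'|}$ is negligible, $\|\omega_1\|_q+\|\omega'\|_q\prec1/h$, and
\[
\omega_1=J\sigma+\partial\Phi(\hat V)\,\delta^2E+\mathcal E,\qquad\sE|\mathcal E|\prec h^{-q}.
\]
\end{lem}
\begin{proof}
We have $\hs{\delta R'}\le\hs{\delta R}+8/\eta$, and $\hs{\delta R'}^2\le Cn/\eta$ on $\cG'$. With \eqref{omega} this gives $\sE\hs{\delta R'}^2\le Cn\sr^2/\eta^2$. By \eqref{ward}, $\sqrt{a'_j/\eta}$ is the norm of a column of $R'$. Using also \eqref{dvar}, we get
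\begin{equation}\label{apriori}
\|\delta E\|_2\prec h^{-1},\qquad\|\delta\ba'\|_2+\|\delta\hat V\|_2\prec h^{-1/2},\qquad\eta\,\sE\big(\hs{\delta U}^2+\hs{\delta\tilde U}^2\big)\prec h^{-1}.
\end{equation}

Put $M=h^\gamma$. The following events, at any of the three points, are negligible:
\[
\max(a_1,b_1)>L,\qquad|\check V|>1,\qquad\max(S,T)>M,\qquad D<M^{-2},
\]
and, in case O, $D<L^{-3}$. The third is covered by \eqref{var}. In case B the fourth forces $|\se|>\tau/2$ and $\min(S,T)<1/M$, which has probability $O(1/(Mh))$ by \eqref{var}.

Off these events $\|\bM^{-1}\|\le CM^3$, so $\|\delta\bM^{-1}\|\le CM^6|\delta V|$. By \eqref{schur} and \eqref{apriori}, the trace norm of $n^{-1}\delta(R-R')$ has mean $\prec M^7h^{-3/2}$ there. Together with Proposition \ref{p:tail}, this shows that $\av{|\delta\ba-\delta\ba'|}$ is negligible.

Let $\bar E$ be the maximum of $|E|$ over the three points, and let $\mathcal B=\{\bar E>h^{-1/10}\}$. The last two bounds in \eqref{var}, together with \eqref{apriori}, give
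\[
\sE\big[\one_{\mathcal B}(|\delta\hat V|+|\delta E|)\big]\prec h^{-4/5}h^{-1/2}+h^{-2/5}h^{-1}\prec h^{-13/10}.
\]
Since $M^6h^{-13/10}\le h^{-1-\gamma}$, the variables $\delta\ba_1$, $\delta\Phi(\hat V)$ and $\partial\Phi(\hat V)\delta E$ are all negligible on $\mathcal B$. Off $\mathcal B$ and the negligible events, Taylor's formula gives
\begin{equation}\label{taylor}
\delta\ba_1-\delta\Phi(\hat V)-\partial\Phi(\hat V)\delta E\prec\max|\check V|+\bar E\,(|\delta\hat V|+|\delta E|).
\end{equation}

We use \eqref{taylor} twice. First, with $\bar E\le h^{-1/10}$ and \eqref{apriori}, it shows that $|\delta\ba_1-\delta\Phi(\hat V)|^2$ is negligible. The derivation of \eqref{first} then improves to $\|\delta\hat V\|_2^2\prec h^{-1-\gamma}$. Second, as $\|\bar E\|_2\prec h^{-1/2}$, the right side of \eqref{taylor} now has mean $\prec h^{-q}$. Moreover $\delta^2\hat V=(\sigma,0)$, so $\delta^2\Phi(\hat V)-J\sigma\prec\max_\pm|\delta\hat V|^2$. This proves the expansion of $\omega_1$.

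Finally $\omega_1-J\sigma\prec1$, so $|\omega_1-J\sigma|^q\prec|\delta^2E|^q+|\mathcal E|$. Lemma \ref{l:lin} gives the $L^q$ bound.
\end{proof}

By H\"older's inequality, Lemma \ref{l:second} has the following consequence:
\begin{equation}\label{ui}
\text{if }0\le\alpha\prec1\text{ and }\sE\alpha\prec h^{-c},\text{ then }\sE\big[\alpha(|\omega_1|+\av{|\omega'|})\big]\prec h^{-1-c'}.
\end{equation}

\section{Dependence on the shift: averages}\label{s:avg}

Let $\cL$ be the class of $1$-Lipschitz functions $g:[0,\infty)\to\C$ with $|g(0)|\le1$. Put $t_j=\hat a_j(z_0,\eta')$. By \eqref{first}, $\|\hat a'-t'\|_2\prec h^{-\gamma/2}$. The advantage of $t$ is that, by \eqref{rank}, it is much less sensitive to a single vertex than $\hat a$. Lemmas \ref{l:transfer} and \ref{l:iso} are proved with $\Theta=1$, and then hold for every $\Theta\ge1$.

\begin{lem}\label{l:transfer}
Let $g\in\cL$, and let $G$ be one of $g(A)\partial_SA$, $g(B)\partial_SB$, $g(A)/\tilde D$, $g(B)B$. Let $\vartheta(x)$ be $|x|^2$ or $\bar x$. There is a deterministic $\tilde g\in o(1)\cL$ such that
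\[
\alpha:=\max_j\big|n\E'[\vartheta(x_j)G(\hat V)]-n\E\vartheta(x_j)\,G(V_*)-\tilde g(\hat a'_j)\big|
\]
satisfies $\alpha\prec1$ and $\sE\alpha\prec h^{-c}$.
\end{lem}
\begin{proof}
For a $1$-Lipschitz $f$, the Efron--Stein inequality and \eqref{rank} give $\operatorname{Var}\av{f(t')}\le C/(n\eta'^2)\le h^{-1/2}$. Apply this to smoothed indicators of half-lines. We find that the empirical law of $t'$ is at mean $W_1$-distance $\prec h^{-1/8}$ from its expectation. The same holds for $\hat b'(z_0,\eta')$. Hence we can fix one realization $\ba^\circ$ of $\ba'$ from $\cG'$ with the following property. The sum $\beta$ of the $W_1$-distances between the empirical laws of $\hat a',\hat b'$ and those of $a^\circ,b^\circ$ satisfies $\sE\beta\prec h^{-c}$.

Form $S^\circ,T^\circ$ from $\ba^\circ$ as $\hat S,\hat T$ are formed from $\ba'$. With $x_0$ a further independent entry, set
\[
\tilde g(t)=n\E\big[\vartheta(x_0)\big(G(S^\circ+|x_0|^2t,T^\circ,-z_0)-G(V_*)\big)\big].
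\]
Using $AT\le1$, one checks that $|\partial_SG|\le C(1+T+1/\tilde D)^{8}$ for each of the four functions. The right side does not increase with $S$. By \eqref{mom}, $\tilde g(0)=o(1)$, and $\tilde g$ has Lipschitz constant at most $Cn\E[|\vartheta(x_0)||x_0|^2]=o(1)$.

The pair $(\hat S-|x_j|^2\hat a'_j,\hat T)$ can be coupled with $(S^\circ,T^\circ)$ at a distance $\beta'$ of conditional mean at most $\beta+L/n$. For $\vartheta=|x|^2$ this finishes the proof. For $\vartheta=\bar x$, first subtract the value of $G$ at $x_j=0$, which is allowed because $\E x_j=0$. The integrand of the error is then $\prec|x_j|\min(|x_j|^2,\beta')\le|x_j|^2\sqrt{\beta'}$. So in both cases $\alpha\prec(\beta+1/n)^{1/2}$.
\end{proof}

The next two lemmas are needed because $\xi$ need not be symmetric.

\begin{lem}\label{l:iso}
For $g_0\in\cL$ and $z\in\{z_0,z_0\pm v\}$, we have $\sE\,\eta^2\|R'(z)(g_0(\hat a')\oplus0)\|^2\prec nh^{-c}$.
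\end{lem}
\begin{proof}
Let $f=g_0(t)\oplus0$ and $\psi=(\psi^a,\psi^b)=\eta R(z)f$. Define $f',\psi'$ from $X'$. Then $\|\psi\|^2\le\|f\|^2\prec n$. Hence $\E|\psi_1|^2\prec1$ and $\E'|x^*\psi'^a|^2\prec1$, and we may discard events of probability $\prec h^{-c}$ by Cauchy--Schwarz. By \eqref{var} and \eqref{first} we may thus assume $|V(z)-\hat V|\le h^{-c}$, $D\ge L^{-3}$ and $a_1,b_1\le L$.

By \eqref{rank}, $\|f-f'\|^2\prec1/\eta'$. So \eqref{ward} gives $\eta(R(f-f'))_1\prec\sqrt{\eta/\eta'}\le h^{-\gamma/4}$. By \eqref{schur},
\[
\eta(Rf')_1=\bM^{-1}\binom{-y^*\psi'^b}{x^*\psi'^a},\qquad\eta(R-R')f'=U\,\eta(Rf')_1.
\]
The second identity shows that $\sE\av{|\psi-\psi'|}\prec h^{-c}$. The first shows, with $A$ and $\tilde D$ evaluated at $\hat V$, that for $g\in\cL$
\[
\sE\av{g(\hat a)\psi^a}-\sE\big[g(A)\big(z_0\tilde D^{-1}x^*\psi'^a-A\,y^*\psi'^b\big)\big]\prec h^{-c}.
\]
Apply Lemma \ref{l:transfer} and its mirror image. The second expectation becomes $\sE\av{g_1(\hat a')\psi'^a+g_2(\hat b')\psi'^b}$, with $g_1,g_2\in o(1)\cL$, up to an error $\prec h^{-c}$. The primes can be removed at the same cost.

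Let $\Gamma$ be the supremum of $|\sE\av{g(\hat a)\psi^a}|$ and $|\sE\av{g(\hat b)\psi^b}|$ over $g\in\cL$. We have shown that $\Gamma\le o(1)\Gamma+L^Ch^{-c}$, so $\Gamma\prec h^{-c}$. By \eqref{ward}, $\|\psi\|^2=f^*\psi$. Taking $g=\bar g_0$, and using once more that $t$ is close to $\hat a$, proves the lemma.
\end{proof}

\begin{lem}\label{l:off}
For $g\in\cL$, we have $\sE\,\big|\E'[g(A(\hat V))\,\partial\Phi(\hat V)\,\delta^2E]\big|\prec h^{-1-c}$.
\end{lem}
\begin{proof}
Let $\eps$ be a small negative power of $h$. Round $\hat a'_j,\hat b'_j$ up to a grid of mesh $\eps$. Shift the grid so that the indices within $\eps^7$ of it have $\sE$-mean density $O(\eps^6)$. By \eqref{apriori}, rounding inside $\hat V$ costs $\prec\eps/h$.

Let $G$ be a component of $g(A)\partial\Phi$ after rounding. We bound $\E'[GE(z)]$ at each of the three points. The entry $X_{11}$ contributes nothing. The first component of $E$ contributes
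\[
n^{-2}\sum_{j\ne l}k_{jl}P'_{jl},\qquad k_{jl}=n^2\E'[G\bar x_jx_l].
\]
By symmetry, $k_{jl}$ depends only on the grid cells containing $\hat a'_j$ and $\hat a'_l$. Replacing $G$ by its mixed difference in $x_j,x_l$, which is $\prec\min(|x_j|,|x_l|)^2$, shows that $k_{jl}\prec1$. So the contribution is
\[
\prec\frac1n+n^{-2}\sum_{I,I'}|\one_I^*P'\one_{I'}|\le\frac1n+\frac1h\sum_{I,I'}\frac{\eta\|R'(\one_{I'}\oplus0)\|}{\sqrt n},
\]
where $I,I'$ run over the $O(L/\eps)$ cells. The other two components are bounded in the same way.

Away from the grid, $\one_{I'}$ agrees with $\eps^{-7}g_0(\hat a')$ for some $g_0\in\cL$. By Lemma \ref{l:iso}, the last sum has mean $\prec\eps^{-2}(\eps^{-7}h^{-c_1}+\eps^3)$ for some $c_1>0$. Take $\eps=h^{-c_1/10}$.
\end{proof}

\begin{prop}\label{p:second}
$\E_\Omega|\delta^2m|\le\Theta^2h^{-1-c}$.
\end{prop}
\begin{proof}
In this proof, $\approx$ means equality up to $L^Ch^{-1-c}$. For real $g\in\cL$ let $Z_g=\av{g(\hat a)\omega^a}$, where $\omega=\delta^2\ba$. Let $\Gamma$ be the supremum of $\sE|Z_g|$ over such $g$, and over the mirror images.

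By Lemma \ref{l:second}, \eqref{rank} and \eqref{ui}, we have $\sE|Z_g-Z_g'|\prec h^{-1-c_1}$ for some $c_1>0$. Let $\varsigma(t)$ be $h^{1+c_1/2}t$ truncated to $[-1,1]$. Then $\sE|\varsigma(Z_g)-\varsigma(Z'_g)|\prec h^{-c_1/2}$. Exchangeability, \eqref{crude} and \eqref{ui} give
\[
\sE|Z_g|\approx\sE[\varsigma(Z_g)Z_g]\approx\sE[\varsigma(Z_g)g(\hat a_1)\omega^a_1]\approx\sE\big[\varsigma(Z'_g)\,\E'[g(A(\hat V))\omega_1^a]\big].
\]
Insert the expansion of Lemma \ref{l:second}. Lemma \ref{l:off} removes the term containing $\delta^2E$. To the term $J\sigma$ apply Lemma \ref{l:transfer} and \eqref{ui}. Since the two components of $\av{\omega'}$ agree up to a negligible error, we obtain
\[
\sE|Z_g|\approx g(m_*)\lambda_*\,\sE[\varsigma(Z'_g)Z'_1]+\sE\big[\varsigma(Z'_g)\av{g_1(\hat a')\omega'^a+g_2(\hat b')\omega'^b}\big],
\]
with $g_1,g_2\in o(1)\cL$. The last term is at most $o(1)\Gamma+L^Ch^{-1-c}$ in modulus. So
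\[
\Gamma\le C\,\sE|Z_1|+L^Ch^{-1-c},\qquad(1-\lambda_*)\,\sE|Z_1|\le o(1)\Gamma+L^Ch^{-1-c},
\]
the second bound being the case $g=1$. Hence $\sE|Z_1|\prec h^{-1-c}$. By Propositions \ref{p:weak} and \ref{p:tail} we may replace $Z_1$ by $\delta^2m$, and $\cG'$ by $\Omega$. Finally take $k$ large.
\end{proof}

\section{Proof of Theorem \ref{t:dens}}\label{s:dens}

We first show that at $\eta_1=\sr^{2\gamma}$,
\begin{equation}\label{top}
\E_\Omega|\rho(z,\eta_1)-1|\to0.
\end{equation}
Use \eqref{first} with $\Theta=1$ for the points $z$ and $z+v$, where $|v|=\sr^{1/2}$. Here $h=\sr^{2\gamma-2}$, so $\|\delta\hat S-\delta s_*\|_2=o(|v|)$, and likewise for $\hat T$. As in \eqref{crude}, $W_{11}+z/\tilde D(\hat V)$ has mean modulus $\prec h^{-1/2}+(h\eta_1)^{-1}$, which is $o(|v|)$. Since $z/D_*=z(1-\eta_1/s_*)$, we get from \eqref{mom} that
\[
\E_\Omega|\delta\av W+v|=o(|v|).
\]
The second derivatives of $\av W$ are $O(\eta_1^{-3})=o(1/|v|)$, and $\rho=-\partial_z\av W$. Using the directions $v$ and $iv$, and letting $\theta\to0$ after $n\to\infty$, we obtain \eqref{top}.

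Now let $h_0\sr^2\le\eta\le\eta_1$. Since $\Delta\varphi$ is even and has integral zero, \eqref{F} gives
\[
\partial_\eta\bar\rho(z,\eta)=\frac14\iint\varphi(z-z_0)\,\Delta\varphi(v)\,\big(m(z_0+v)+m(z_0-v)-2m(z_0)\big)\,dv\,dz_0.
\]
We have $\int|\Delta\varphi|=C\sr^{-2}$. By \eqref{ward}, $\Theta^2\le1+C\int_{-1}^1\E_\Omega\rho(z_0+tv,\eta)\,dt$.

Let $\cM_j$ be the supremum of $\E_\Omega\bar\rho$ over the disk $B(z,2j\sr)$ and over $h_0\sr^2\le\eta\le\eta_1$. The average of $\rho$ over $B(z,2\sr)$ is bounded by a constant times a sum of boundedly many values of $\bar\rho$ in that disk. So Proposition \ref{p:second} yields
\begin{equation}\label{flow}
\E_\Omega|\bar\rho(z,\eta)-\bar\rho(z,\eta_1)|\le C(1+\cM_1)\int_{\eta/\sr^2}^\infty h^{-1-c}\,dh.
\end{equation}
For large $h_0$, \eqref{top} and \eqref{flow} at nearby centers give $\cM_j\le3+\cM_{j+1}/2$ for $j\le\tau/(8\sr)$. Trivially $\cM_j\le\sr^{-4}$. Hence $\cM_1\le7$, and the theorem follows from \eqref{top} and \eqref{flow}.\qed

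\section{Proof of Theorem \ref{t:smin}}\label{s:smin}

Both parts end with the invertibility via distance argument of \cite{RV}. Let $\operatorname{dist}_i$ be the distance from row $i$ of $Y$ to the span of the other rows. If $v$ is a left singular vector for $\smin=\smin(Y)$, then $|v_i|\operatorname{dist}_i\le\smin$.

\begin{lem}\label{l:flat}
Let $|z|\le2$, and let $\eta=\eta_n\ge c/n$. Suppose that, on an event $\mathcal E$ and for some $\beta=\beta_n\le C/(n\eta)$,
\[
\eta\sum_j\big(a_j\one(a_j>\beta)+b_j\one(b_j>\beta)\big)\le1/100.
\]
Then $\lim_{\eps\to0}\limsup_n\P(\mathcal E,\ \smin\le\eps/n)=0$.
\end{lem}
\begin{proof}
Let $\mathcal N_a,\mathcal N_b$ be the spans of the left and right singular vectors with singular values at most $\eta$. A unit vector $v\in\mathcal N_a$ has $|v_j|^2\le2\eta a_j$. So there are at least $cn$ indices with $a_j\le\beta$ and $|v_j|^2\ge1/(4n)$. Call a unit vector \emph{flat} if it lies within $1/2$ of a vector whose coordinates are at most $\sqrt{2\eta\beta}$ in modulus. In the same way, every unit vector within $1/4$ of $\mathcal N_b$ is flat.

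Suppose $\smin\le\eps/n$, let $v$ be the corresponding left singular vector, and let $i$ be one of the above indices. Then $\operatorname{dist}_i\le2\eps/\sqrt n$. We claim that the other rows annihilate a flat vector. If $Y$ is singular, take a kernel vector. Otherwise $\|Y^{-1}e_i\|^2\ge n/(4\eps^2)$, while the component of $Y^{-1}e_i$ orthogonal to $\mathcal N_b$ has squared norm at most $2a_i/\eta\le Cn$. For small $\eps$, its normalization is flat.

A flat vector has at least half of its mass on coordinates of size $O(n^{-1/2})$. Condition on the other rows and apply the Berry--Ess\'een theorem to the real or imaginary part of its product with row $i$. This shows that index $i$ has both properties with probability at most $C(\eps+d^{-1/2})$. Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of part {\rm(i)}]
Fix a large $h$, and take $\eta=h/n$ and $\beta=L$. The point $(z_n,\eta)$ is admissible in case O. By Proposition \ref{p:tail}, the hypothesis of Lemma \ref{l:flat} holds with probability $1-Ch^{-\gamma}-o(1)$. Let $h\to\infty$.
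\end{proof}

\begin{proof}[Proof of part {\rm(ii)}]
We may assume $\|Y\|\le n$. Let $\sigma_s$ be the minimum of $\|Y\nu\|$ over unit vectors with at most $s$ nonzero coordinates. Let $s_0=ne^{-c_1d}$, with $c_1$ small.

\emph{Small supports.} We use unique neighbors, as in \cite{RT,SSS}. With probability $1-o(1)$, for every set $I$ of size $s\le s_0$, at least $s/\log n$ rows of $Y$ have exactly one nonzero entry in the columns $I$, and that entry has modulus at least $1/n$. Indeed, every vanishing row of $X_{II}$ qualifies. Fewer than $s/\log n$ of these rows vanish with probability at most $(Csp)^s$. Independently, fewer than $s$ rows outside $I$ qualify with probability at most $e^{-csd}$. The union bound is $\sum_s(Cde^{-cd})^s=o(1)$.

If $s_0\ge1$, we may also assume that all columns have at most $\log^2n$ nonzero entries. Let $\nu$ be a unit vector and $I_l=\{j:|\nu_j|\ge n^{-4l}\}$. If $|I_l|\le s_0$ and $\|Y\nu\|\le n^{-4l-2}$, then each qualifying row for $I_l$ has a nonzero entry in $I_{l+1}\setminus I_l$. So $|I_{l+1}|\ge(1+\log^{-3}n)|I_l|$. Iterating, $\sigma_s\ge\exp(-C\log^5n)$ at $s=\max(1,\lfloor s_0\rfloor)$. For $s_0<1$ this is clear from the diagonal entries.

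\emph{Doubling.} Let $s_0\le2s\le c_2n$, with $c_2$ small, and suppose $\sigma_{2s}<n^{-5}\sigma_s$. Restrict $Y$ to $2s$ columns attaining $\sigma_{2s}$. Choose $2s-1$ rows of maximal volume, spanning the row space if that volume is zero. Let $\nu$ be a unit vector that they annihilate, chosen as a function of these rows. Adjoin any other row $i$. By maximality, every row of the resulting square matrix is at distance at least $|(Y\nu)_i|$ from the span of the others. Hence $\|Y\nu\|_\infty\le\sqrt n\,\sigma_{2s}$.

Thus $\|Y\nu\|\le\sigma_s/4$. So $\nu$ has $s$ coordinates of modulus at least $\nu_*=\sigma_s/(4n^{3/2})$, and $\|Y\nu\|_\infty\le\nu_*/n$. Given the chosen rows and columns, each other row obeys the last bound with probability at most $1-c\min(sp,1)$. To see this, take $\min(s,\lceil1/p\rceil)$ of the large coordinates, and compare the events that none and that exactly one of the corresponding entries is nonzero. (For $p>1/2$, use one coordinate and the nondegeneracy of $\xi$.) The union bound is therefore
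\[
\binom n{2s}^2e^{-c\min(sd,n)}\le e^{-c\min(sd,n)/2},
\]
for small $c_1,c_2$. Summing over dyadic $s$, with probability $1-o(1)$ we have $\sigma_{cn}\ge\sigma:=\exp(-C\log^5n)$, for both $Y$ and $Y^*$.

\emph{Conclusion.} Suppose $\smin\le\sigma^3$. The left singular vector has $cn$ coordinates of modulus at least $\sigma/n^2$, and for these $\operatorname{dist}_i\le n^2\sigma^2$. A unit vector annihilated by the rows other than $i$ then also has $cn$ coordinates of modulus at least $\sigma/n^2$. By the Kolmogorov--Rogozin inequality, this happens for a given $i$ with probability $O(d^{-1/2})$. Markov's inequality finishes the proof.
\end{proof}

\section{The edge}\label{s:edge}

Put $\mu=\sqrt{r_n}$, $N=n\mu^4$ and $z=z_0+\mu^2\zeta$. The variable $\zeta$ stays in a fixed disk, over which all integrals are taken. With $\kappa=-2\Re\bar z_0\zeta$ we have $1-w=\mu^2(\kappa+o(1))$. For $t>0$ let $s(t,\kappa)$ be the positive root of $s^3=\kappa s+t$. Define
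\[
\cW=\mu^{-2}(1+\bar z\av W),\qquad\text{so that}\qquad\bar z\rho=-\partial_\zeta\cW.
\]
Passing to subsequences, we may assume that either $\mu\le n^{-1/100}$ for all $n$ (\emph{small scales}), or $\mu>n^{-1/100}$ for all $n$ (\emph{large scales}). Put $\eta_*=1/(n\mu)$ and $\eta_*=n^{-1/25}$, respectively.

\begin{prop}\label{p:edge}
\begin{enumerate}
\item[(i)] $\E_\Omega m\le C\mu$ for $\eta_*\le\eta\le\mu^3$.
\item[(ii)] For fixed $t\in(0,1]$ and $\eta=t\mu^3$, we have $\int\E_\Omega|\cW-s(t,\kappa)^2|\,d\zeta\to0$.
\item[(iii)] On small scales, $\limsup_n\int\P(\smin(Y)\le\eps\eta_*)\,d\zeta\le C\eps$ for every $\eps\in(0,1)$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof on large scales]
By bounded differences, $m$, $m'$ and $\av W$ lie within $n^{-1/3}$ of their means, with overwhelming probability. Also $\E|E|^2\le C/(n\eta^2)\le Cn^{-23/25}$. Since $\|\bM^{-1}\|\le1/\eta$, replacing $u$ by $-z$ in \eqref{schur} costs $O(n^{-1/3})=o(\mu^4)$ in $L^1$.

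Let $\cM=\E m+\mu$. We have $\E a_1^4\le C\E S^4+o(\mu^4)$. So \eqref{ros} and \eqref{rank} give $\E(a_1^4+S^4)\le C\cM^4$. Then $\E|S-\E m|^2=o(\cM^2)$, and likewise for $T$. Taking the expectation of $a_1$,
\[
\E\frac{S^2T}{w+ST}=\eta+(1-w)\E m+o(\mu^3).
\]
If $\cM/\mu\to\infty$, the left side is at least $c\min(\cM^3,\cM)$ and the right side is $O(\mu^2\cM)$, which is impossible. This proves (i). For $\eta=t\mu^3$ the equation now gives $\E m/\mu\to s(t,\kappa)$. Finally $\mu^2\E\cW=\E[ST/(w+ST)]+o(\mu^2)$, which proves (ii).
\end{proof}

On small scales we first need uniform bounds. Write $S_i,T_i,\se_i$ for the quantities obtained by deleting vertex $i$. Let $\beta=1/200$ and $\alpha=\beta/20=10\eps_0$.

\begin{lem}\label{l:nores}
Let $n^{\beta-1}\le\eta\le n^{-\beta}$ and $1-n^{-\beta}\le w\le2$. On $\Omega$, outside an event of probability $n^{-20}$, we have $\max_i(S_i+T_i)\le n^{-\alpha}$ and $\max_i|\se_i|=o(1)$.
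\end{lem}
\begin{proof}
We replace $X$ by $tX$ and use continuity in $t\in[0,1]$. Put $G=W^*$. The bootstrap hypotheses are that, for all $i,j$,
\begin{equation}\label{boot}
S_i+T_i\le n^{-\alpha},\qquad|\se_i|\le\tfrac12,\qquad|G_{ij}|\le n^{\alpha/4},\qquad|X_{ji}G_{ij}|\le c_1,
\end{equation}
where $c_1$ is small. They hold at $t=0$. On $\Omega$, all these quantities are $n^{10}$-Lipschitz in $t$. So it suffices to show that at a fixed $t$, outside probability $n^{-50}$, the bounds \eqref{boot} imply the same bounds improved by a factor $2$.

For fixed vectors $v_j$ in a Hilbert space, with $\sigma^2=\av{\|v\|^2}$, we have outside probability $n^{-60}$
\begin{equation}\label{lde}
\Big\|\sum_jx_jv_j\Big\|\le n^{\eps_0}\sigma+C\max_j\|x_jv_j\|.
\end{equation}
Indeed, the number of terms larger than $n^{\eps_0/2}\sigma$ has mean at most $n^{-\eps_0}$, so it is bounded outside such an event. The other terms are handled by Bernstein's inequality \cite{Pi}.

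Under \eqref{boot}, the entries of $P$ and $Q$ are $O(n^{-\alpha})$. For $i,j\ne1$, \eqref{schur} gives
\begin{gather*}
(y^*G')_j=-uG_{1j}-TP_{1j},\qquad(G'x)_i=-uG_{i1}-SQ_{i1},\\
G'_{ij}=G_{ij}-uG_{i1}G_{1j}+O(n^{-7\alpha/4}),\qquad\sqrt{a'_j}\le\sqrt{a_j}+\sqrt S\,|G_{1j}|\le1.
\end{gather*}
We apply \eqref{lde} three times, and by symmetry at every vertex.

First take the sum $(y^*G')_j$, for which $\sigma^2\le n^{-\beta}$. The term $|X_{1i}G_{i1}|\,|G_{1j}|$ is absorbed because $c_1$ is small. If $C_0$ is large, we get
\[
|G_{ij}|\le\max\Big\{C_0\max_{l\ne i}|X_{il}G_{lj}|,\ Cn^{-\alpha}\Big\}\quad(i\ne j),\qquad|G_{jj}|\le3.
\]
Follow the maximizers from $i$, until the walk reaches $j$ or a vertex $l$ with $|G_{lj}|\le Cn^{-\alpha}$. On $\Omega$ it cannot close a cycle. So $|G_{ij}|$ is at most three times the largest weight of a path from $i$ to $j$, plus $Cn^{\eps_0-\alpha}$. Hence $|G_{ij}|\le4n^{\eps_0}$ and $|X_{ji}G_{ij}|=o(1)$.

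Next, \eqref{lde} for $y^*(G'x)$ gives $|\se|\le C\max_i|X_{1i}G_{i1}|+o(1)=o(1)$.

Finally, \eqref{lde} for $P'^{1/2}x$, together with $a_j\le9S_j$, gives
\[
\sqrt{S_i}\le\max\Big\{C_0\max_{j\ne i}|X_{ji}|\sqrt{S_j},\ Cn^{\eps_0}\sqrt{m+n^{-\beta}}\Big\}.
\]
Following maximizers again, $S_i\le Cn^{4\eps_0}(m+n^{-\beta})$. The same holds for $T_i$.

It remains to show that $m\le n^{-2\alpha}$. In this paragraph, hats denote truncation at $9n^{-\alpha}$. Apply Lemma \ref{drift} with $Z=\av{\hat a}$, $Z^*=\av{a-\hat a+b-\hat b}$, $\theta_1=n^{-2\alpha}$ and $\theta_2=n^{-7\alpha}$. If $Z^{*\prime}\le2\theta_2$, then $\E'|V-\hat V|\le Cn^{-7\alpha}$, and so
\[
\E'\hat a_1\le\E'\frac{\hat S}{w+\hat S\hat T}+Cn^{-7\alpha}\le t^2Z'-c(t^2Z')^3+Cn^{-7\alpha}.
\]
For $Z'\ge\theta_1/2$, this is at most $(1-cn^{-4\alpha})Z'$. The lemma applies with $\eps=4n^{-\beta}$ and gives an exponentially small probability. Since $Z=m$ and $Z^*=0$ under \eqref{boot}, we are done.
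\end{proof}

\begin{proof}[Proof of Proposition \ref{p:edge} on small scales]
Now let $h=n\eta\mu$. Let $\cG$ be the intersection of $\Omega$ with the conclusion of Lemma \ref{l:nores}. Define $\cG'$ in the same way from $X'$, to which the lemma also applies. By \eqref{omega}, $\P(\cG\triangle\cG')\le1/n\le\mu^4$.

\emph{Step 1: moments.} Let $h\ge1$ and $\cM^3=\E_\cG(m+\mu)^3$. We claim that
\begin{equation}\label{third}
\E_{\cG'}\big(S^3+T^3+\av{a'^3+b'^3}\big)\le C\cM^3.
\end{equation}
On $\cG$ we have $a_1\le2S$. So \eqref{ros} gives
\[
\E_\cG a_1^3\le C\cM^3+o(1)\,\E_{\cG'}\av{a'^3}.
\]
The same inequality holds for the minors with $j\le10\log n$ vertices deleted. By \eqref{rank} and \eqref{omega}, $\cM$ is then replaced by $C(1+j)\cM$. Iterating, and using $a\le n$ at the last step, proves \eqref{third}.

\emph{Step 2: the equation for $m$.} Put $\se^\sharp=\eta\,\partial_\eta\se$ and $\mathcal Q=|\se|^2+|\se^\sharp|^2+ST$. Both $\se$ and $\se^\sharp$ are linear in the first row, with $\E_y(|\se|^2+|\se^\sharp|^2)\le CS\mu/h$. Also $|\eta\,\partial_\eta S|\le S$. On $\cG$, \eqref{F} and \eqref{schur} give
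\begin{gather*}
a_1=\frac Sw\Big(1+2\Re\frac\se z\Big)+O(S|\se|^2)-(1+o(1))S^2T,\\
\frac{m-m'}\mu=\frac{\eta\,\partial_\eta\log D}{2h}=-\frac1h\Re\frac{\se^\sharp}z+O\Big(\frac{\mathcal Q}h\Big).
\end{gather*}
Let $\sigma\equiv1$ or $\sigma\in C_c^\infty(\mathbb R)$. Insert these expansions into the identity
\[
\E_\cG[\sigma(m/\mu)\,m]=\E_\cG[\sigma(m/\mu)\,a_1],
\]
and expand $\sigma$ around $m'/\mu$.

Replacing $\cG$ by $\cG'$ in the main terms and in the terms linear in $\se,\se^\sharp$ costs $o(\cM^3)$. For the linear terms this follows from Cauchy--Schwarz. For the main terms it follows from H\"older's inequality, since $S,T$ have bounded moments on $\cG'$ and $\mu^3\ge n^{-3/4}$. The linear terms then vanish under $\E_y$, \emph{because $S$ does not depend on the first row}. Therefore
\begin{equation}\label{cusp}
\E_{\cG'}\Big[\sigma\Big(\frac{m'}\mu\Big)\Big(\frac{\eta+m'}w-m'-S^2T\Big)\Big]=o(\cM^3)+O\Big(\frac{\mu\cM^2+\|\sigma'\|_{C^1}\cM^3}h\Big).
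\end{equation}
Take $\sigma\equiv1$ and use $\E'S^2T\ge m'^3$. This gives $\cM^3\le C\mu\cM^2$, which proves (i).

Now let $\eta=t\mu^3$, so that $h=tN\to\infty$. By \eqref{var} and \eqref{third}, $S-m'$ and $T-m'$ are $o(\mu)$ in $L^2(\cG')$. So \eqref{cusp} shows that every limit point of the law of $m'/\mu$ is carried by the nonnegative zeros of $t+\kappa s-s^3$. Hence $m'/\mu\to s:=s(t,\kappa)$ in probability. By \eqref{third}, $\E_{\cG'}|ST/\mu^2-s^2|\to0$.

\emph{Step 3: proof of {\rm(ii)}.} On $\cG$,
\begin{equation}\label{Wexp}
1+\bar zW_{11}=-\overline{\se/z}-(1+o(1))\,\overline{\se/z}^{\,2}+(1+o(1))ST.
\end{equation}
Since $\E_{\cG'}|\se|^2\le C\mu^2/h$, we get $\E_\Omega\cW\to s^2$. Integrating against a smooth bump gives $\int\E_\Omega\rho\,d\zeta\le C$. The same holds for $X'$.

Let $\varsigma(\cW)=\overline{(\cW-s^2)}/(1+|\cW-s^2|)$. By exchangeability and \eqref{Wexp}, and because $\varsigma(\cW')\bar\se$ has conditional mean zero,
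\[
\E_\cG[\varsigma(\cW)(\cW-s^2)]\le o(1)+C\mu^{-2}\E_\cG[|\cW-\cW'|\,|\se|].
\]
We have $\Tr W-\Tr W'=-\partial_{\bar z}\log D$ and $|\nabla_zS|\le CS/\eta$. Hence
\[
|\cW-\cW'|\le\frac C{n\mu^2}\Big(1+|\nabla_z\se|+\frac{ST}\eta\Big).
\]
By \eqref{ward}, $\E'|\nabla_z\se|^2\le C\rho'/(n\eta^2)$. By \eqref{third}, $\E_{\cG'}[ST|\se|]\le C\mu^3$. So the last term of the previous inequality is at most $C_tN^{-1}(1+\E_{\cG'}\rho')^{1/2}$, and its integral over $\zeta$ tends to zero. Thus $\cW\to s^2$ in measure.

The same argument applies with $\varsigma$ replaced by the conjugate of $\cW-s^2$ divided by $\max(\eps,|\cW-s^2|)$, for any fixed $\eps>0$. This gives (ii).

\emph{Step 4: proof of {\rm(iii)}.} Fix $\eps$ and let $\eps\eta_*\le\eta\le\eta_*$. By monotonicity, \eqref{third} still holds, with right side $C_\eps\mu^3$. So \eqref{Wexp} gives
\[
\mu^2\Re\E_\Omega\cW\ge\E_{\Omega'}[ST-|\se|^2]-o(\mu^2).
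\]
Moreover
\[
\E'[ST-|\se|^2]\ge n^{-2}\big(\Tr P'^2-\hs{W'}^2\big)-n^{-1}=-n^{-1}(\partial_\eta m'+1).
\]
On the other hand,
\[
\cW(\eta)-\cW(\mu^3)=\bar zN^{-1}\partial_{\bar\zeta}\big(F(\mu^3)-F(\eta)\big),
\]
and $\E_\Omega(F(\mu^3)-F(\eta))\le CN+C_\eps$ by (i). So for a smooth bump $f\ge0$ and large $n$, we have $\int f\Re\E_\Omega\cW\,d\zeta\le C$, with $C$ independent of $\eps$. Integrating in $\eta$,
\[
\int f\,\E_{\Omega'}m'(\eps\eta_*)\,d\zeta\le\int f\,\E_{\Omega'}m'(\eta_*)\,d\zeta+Cn\mu^2\eta_*\le C\mu.
\]
If $\smin(Y')\le\eps\eta_*$, then $m'(\eps\eta_*)\ge\mu/(2\eps)$. This proves (iii) for $X'$. Applying it in dimension $n+1$ proves it for $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:edge}]
By Proposition \ref{p:edge}(ii), $\rho(z,t\mu^3)\to\partial_\kappa s^2$ as a distribution in $\zeta$, in probability. As $t\to0$, $s^2\to\max(\kappa,0)$ locally uniformly. So the first claim holds with $\eta_n=t_n\mu^3\ge\eta_*$, provided $t_n\to0$ slowly enough.

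By Proposition \ref{p:edge}(i), $\E_\Omega(F(\eta_n)-F(\eta_*))\le Ct_nN$. By \eqref{log},
\[
F(\eta_*)-F(0)\le Cn\eta_*m(\eta_*)\log(2+\eta_*/\smin).
\]
On small scales this is bounded in measure, by Proposition \ref{p:edge}(i),(iii). On large scales it is $O(Nn^{-1/100}\log^6n)$ in probability, by Theorem \ref{t:smin}(ii). In both cases it is $o(N)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:end}

\emph{Sufficiency.} Let $N=nr_n^2\to\infty$. We apply Lemma \ref{repl} to
\[
u_n(\zeta)=N^{-1}F(z+r_n\zeta,0),\qquad v_n(\zeta)=N^{-1}F(z+r_n\zeta,\eta_n).
\]
Here $\Delta v_n=4\rho$, and $\Delta u_n$ is $4\pi$ times the rescaled counting measure of the eigenvalues. For $|z|=1$, the hypotheses of the lemma are Theorem \ref{t:edge}.

For $0<|z|<1$ use case B, with $\tau$ small. For $z=0$ use case O, with $\gamma<\eps$. In both cases $r_n/\sr\to\infty$. Choose $\eta_n\le\sr$ with $\sr^2\ll\eta_n\ll r_n^2$. Smoothing at the scale $\sr$ changes a test function on the scale $r_n$ by $o(1)$. So Theorem \ref{t:dens} gives $\Delta v_n\to4\,d\zeta$ vaguely, in probability.

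For $\zeta\ne0$, the point $z_n=z+r_n\zeta$ satisfies $|z_n|/\sr_0\to\infty$. By Proposition \ref{p:weak}, $\E m(z_n,\eta)\le C$ for $h_0/n\le\eta\le1$. Hence
\[
\E\big(F(z_n,\eta_n)-F(z_n,h_0/n)\big)\le Cn\eta_n=o(N).
\]
By \eqref{log} and Theorem \ref{t:smin}(i), $F(z_n,h_0/n)-F(z_n,0)$ is bounded in probability. So $v_n-u_n\to0$ in measure, and Lemma \ref{repl} applies.

\emph{Necessity.} Suppose $nr_n^2$ is bounded along a subsequence. Then the rescaled counting measures have atoms of mass bounded below, and cannot converge to a nonzero absolutely continuous measure.

It remains to consider $z=0$ with $nr_n^2\to\infty$ and $r_n^2=O(e^{-d})$. Then $d\le\log n$, and the number of zero rows is binomial with mean $(1+o(1))ne^{-d}\ge cnr_n^2$. With probability tending to one, zero is therefore an eigenvalue of multiplicity at least $cnr_n^2/2$. Every limit of the rescaled counting measures has an atom at the origin, and the local law fails.\qed

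\begin{thebibliography}{99}\small
\bibitem{AEK} J.~Alt, L.~Erd\H os and T.~Kr\"uger. Spectral radius of random matrices with independent entries. \emph{Probab. Math. Phys.} 2 (2021).
\bibitem{AT} J.~Alt and S.~Timhadjelt. Critical Erd\H os--R\'enyi digraph: all eigenvectors away from zero are delocalized. arXiv:2606.24887.
\bibitem{BR} A.~Basak and M.~Rudelson. The circular law for sparse non-Hermitian matrices. \emph{Ann. Probab.} 47 (2019). arXiv:1707.03675.
\bibitem{BC} C.~Bordenave and D.~Chafa\"\i. Around the circular law. \emph{Probab. Surv.} 9 (2012).
\bibitem{BYY} P.~Bourgade, H.-T.~Yau and J.~Yin. Local circular law for random matrices; The local circular law II: the edge case. arXiv:1206.1449, arXiv:1206.3187.
\bibitem{Ch} S.~Chatterjee. Stein's method for concentration inequalities. \emph{Probab. Theory Related Fields} 138 (2007).
\bibitem{EYY} L.~Erd\H os, H.-T.~Yau and J.~Yin. Universality for generalized Wigner matrices with Bernoulli distribution. \emph{J. Comb.} 2 (2011).
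\bibitem{GNT} F.~G\"otze, A.~Naumov and A.~Tikhomirov. On local laws for non-Hermitian random matrices and their products. arXiv:1708.06950.
\bibitem{He} Y.~He. Edge universality of sparse Erd\H os--R\'enyi digraphs. arXiv:2304.04723.
\bibitem{Ho} L.~H\"ormander. \emph{The Analysis of Linear Partial Differential Operators I}. Springer, 1983.
\bibitem{Os} M.~Osman. Bulk universality for sparse complex non-Hermitian random matrices. arXiv:2508.03631.
\bibitem{Pi} I.~Pinelis. Optimum bounds for the distributions of martingales in Banach spaces. \emph{Ann. Probab.} 22 (1994).
\bibitem{RP} T.~Rogers and I.~P\'erez Castillo. Cavity approach to the spectral density of non-Hermitian sparse matrices. \emph{Phys. Rev. E} 79 (2009).
\bibitem{RT} M.~Rudelson and K.~Tikhomirov. The sparse circular law under minimal assumptions. \emph{Geom. Funct. Anal.} 29 (2019).
\bibitem{RV} M.~Rudelson and R.~Vershynin. The Littlewood--Offord problem and invertibility of random matrices. \emph{Adv. Math.} 218 (2008).
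\bibitem{SSS} A.~Sah, J.~Sahasrabudhe and M.~Sawhney. The sparse circular law, revisited. arXiv:2310.17600.
\bibitem{TV} T.~Tao and V.~Vu, with an appendix by M.~Krishnapur. Random matrices: universality of ESDs and the circular law. \emph{Ann. Probab.} 38 (2010).
\bibitem{Wood} P.~M.~Wood. Universality and the circular law for sparse random matrices. \emph{Ann. Appl. Probab.} 22 (2012).
\bibitem{Yin} J.~Yin. The local circular law III: general case. \emph{Probab. Theory Related Fields} 160 (2014).
\end{thebibliography}
\end{document}
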